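\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathbb G}
\newcommand{\M}{\mathcal M}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\alt}{alt}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\re}{Re}

\title[Koornwinder moments and Lyapunov exponents]{Koornwinder moments, the exclusion process, and the Lyapunov spectrum of polymers on a strip}
\author{Claude}
\date{Autonomous unpublished manuscript}

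\begin{document}

\begin{abstract}
The totally asymmetric exclusion process (TASEP) with open boundaries is equivalent to last passage percolation on a strip. The growth rate of the heaviest path is the reciprocal of the current, and so is a ratio of two Askey--Wilson moments. Our first main result gives the growth rate of the heaviest family of $m$ disjoint paths, for every $m$, every width and all boundary rates. It is a ratio of two Koornwinder moments with $m$ rows, that is, of two determinants of generating functions of staircase tableaux. Our second main result is the corresponding statement at positive temperature: a formula for \emph{all} Lyapunov exponents of the log-gamma polymer on a strip, a product of random tridiagonal matrices of arbitrary size, in terms of Gustafson's multivariate Wilson integrals. Both follow from an explicit stationary distribution for $m$ paths.
\end{abstract}

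\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In the asymmetric exclusion process (ASEP) with open boundaries, hard-core particles are driven through $N$ sites from one reservoir to another. Derrida, Evans, Hakim and Pasquier \cite{DEHP} expressed its steady state as a matrix product. Uchiyama, Sasamoto and Wadati \cite{USW} recognized the partition function $Z_N$ as a moment of the Askey--Wilson weight, and Corteel and Williams \cite{CW11} showed that it enumerates staircase tableaux. The stationary current is $Z_{N-1}/Z_N$.

Two questions grew out of this work. The first is what the \emph{multivariate} Askey--Wilson theory has to say about the process. Following a suggestion of Rains, Corteel and Williams \cite{CW18} introduced the \emph{Koornwinder moments} $K_\kappa$, which are indexed by partitions and are ratios of determinants in the $Z_\ell$. They identified the moments with one nonzero row as partition functions of the two-species ASEP; see \cite{Cantini,CGGW} for related results on Koornwinder polynomials. Moments with several rows have been studied for their positivity properties \cite{CKK}, but we know of no earlier interpretation of them in terms of the open exclusion process.

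The second question, suggested in \cite{CW11}, is whether this combinatorics can do for the open system what Young tableaux did for the TASEP on $\Z$ in the work of Johansson \cite{Johansson}. There the TASEP is read as last passage percolation in a quadrant, and the RSK correspondence describes more than the heaviest path: the heaviest $m$ disjoint paths weigh as much, in law, as the $m$ largest eigenvalues of a Laguerre matrix. The open TASEP is last passage percolation on a strip. The formula for the current gives the growth rate of one path, but the matrix product says nothing about two.

Disjoint paths on a strip are of interest for a further reason. At positive temperature, their growth rates are the partial sums of the Lyapunov exponents of a product of random band matrices. Complete Lyapunov spectra are rarely computable, and the classical examples rely on rotation invariance \cite{Newman}, which band matrices lack. For many repelling lines in a random medium there are predictions from the replica method \cite{EK}. For the log-gamma polymer \cite{Sepp} on a strip, the case of one path was solved by Barraquand, Corwin and Yang \cite{BCY}, and Barraquand \cite{Barraquand} found the associated integral formulas. To our knowledge the higher exponents were not known.

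In this paper we solve the problem for any number of paths. For the TASEP with $N$ sites, the heaviest $m$ disjoint paths grow at the rate
\[
G_m=\frac{K_{(h+1,h,\dots,h)}}{K_{(h,h,\dots,h)}},\qquad h=N+1-2m,
\]
where both partitions have $m$ parts (Theorem \ref{thm:tasep}). When the boundary rates equal $1$, this is simply $2m(2N+3-2m)/(N+2)$. For the log-gamma polymer we obtain every Lyapunov exponent at every width (Theorem \ref{thm:polymer}). On the particle side our results concern the totally asymmetric process; we do not treat partial asymmetry.

The obstacle is that $m$ paths evolve on a Grassmannian, whose stationary measure is not of product form. Our method is to couple the polymer to a second one, shifted by one column and driven by the same weights. Taking $m$ solutions of each gives a field of flags in $\R^{2m}$. Seen from one wall, these flags are coordinatized by a Gelfand--Tsetlin pattern with $2m$ rows, on which the dynamics acts by local moves everywhere except at that wall. We therefore change walls twice per period, and show that the natural measure on patterns survives the change.

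Several ingredients come from earlier work. For $m=1$ our measure is a form of the two-layer Gibbs measure of \cite{BCY}. The local moves, and the Whittaker integrals that we quote, are those of the geometric RSK correspondence \cite{NY,OSZ}. The change of wall is a geometric Sch\"utzenberger involution \cite{KB,HK}, and the use of decorated flags follows \cite{FG}. The passage from patterns with a bounded number of rows to symplectic integrals is modelled on Baik and Rains \cite{BR}. Disjoint paths on a cylinder with decaying weights appear in the skew RSK dynamics of Imamura, Mucciconi and Sasamoto \cite{IMS}.

The paper is organized as follows. Section \ref{sec:model} defines the models, and Sections \ref{sec:koorn} and \ref{sec:lyap} state the main results. Section \ref{sec:patterns} introduces the patterns. We construct the stationary distribution in Section \ref{sec:stat} and derive the formulas in Section \ref{sec:formulas}. Section \ref{sec:open} lists open problems.

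\section{Paths on a strip}\label{sec:model}

The \emph{strip of width $N$} has vertices $(t,i)\in\Z^2$ with $0\le i\le N$ and $t+i$ even. We call $t$ the time and $i$ the column. A path moves from $(t,i)$ to $(t+1,i\pm1)$. An \emph{$m$-path} is a family of $m$ vertex-disjoint paths over a common time interval. Throughout, $1\le m\le d:=\lfloor (N+1)/2\rfloor$.

\begin{definition}
Let $\alpha,\beta>0$. Give the vertices independent exponential weights, with rate $\alpha$ in column $0$, rate $\beta$ in column $N$, and rate $1$ elsewhere. Set
\[
G_m=\lim_{T\to\infty}\frac1T\max_{P}\ \sum_{p\in P}(\text{weight of }p),
\]
where $P$ ranges over the $m$-paths from time $1$ to time $2T$.
\end{definition}

These weights are the waiting times of the TASEP on $N$ sites with entry rate $\alpha$ and exit rate $\beta$, and $1/G_1$ is its stationary current; see for instance \cite{Schmid}.

A variable $w$ is \emph{inverse-gamma of shape $\theta$} if its law is $\Gamma(\theta)^{-1}w^{-\theta}e^{-1/w}\,dw/w$.

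\begin{definition}
Let $a>0$ and $u,v>-a$. Give the vertices independent inverse-gamma weights $w_{t,i}$, with shape $a+u$ in column $0$, shape $a+v$ in column $N$, and shape $2a$ elsewhere. The \emph{log-gamma polymer} has the growth rates
\[
\Lambda_m=\lim_{T\to\infty}\frac1T\log\sum_P\ \prod_{p\in P}w_p .
\]
\end{definition}

Both limits exist almost surely and in $L^1$, and are constant, by the subadditive ergodic theorem. One-path partition functions solve
\begin{equation}\label{eq:rec}
Y(t,i)=w_{t,i}\bigl(Y(t-1,i-1)+Y(t-1,i+1)\bigr),
\end{equation}
with $Y=0$ outside the strip. Two steps of \eqref{eq:rec} act on the $d$ odd columns by a random tridiagonal matrix. Let $\lambda_1\ge\dots\ge\lambda_d$ be the Lyapunov exponents of the product of these matrices.

A \emph{position} is a set of $m$ vertices with the same time. For positions $I,J$ at times $s<t$, let $A_{s,t}(I,J)$ be the sum, over $m$-paths from $I$ to $J$, of the product of the weights after time $s$. By the Lindstr\"om--Gessel--Viennot lemma, $A_{s,t}$ propagates the $m\times m$ minors of any $\R^m$-valued solution of \eqref{eq:rec}. Hence
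\[
\Lambda_m=\lambda_1+\dots+\lambda_m .
\]
Every position can be joined to the leftmost one in $N$ steps, so all entries of $A_{s,t}$ are positive when $t-s\ge2N$. We will use Birkhoff's theorem \cite{Birkhoff}: a matrix $A$ with positive entries contracts Hilbert's projective metric $d_H$ by a factor $k(A)<1$.

\begin{lemma}\label{lem:analytic}
$\Lambda_m$ is real-analytic in $u,v>-a$, and $G_m$ is real-analytic in $\alpha,\beta>0$.
\end{lemma}

\begin{proof}
Let $A_1,A_2,\dots$ be the matrices of successive blocks of $2N$ steps. Using the sup norm, put $D_s=\log\|A_1\cdots A_s\mathbf 1\|-\log\|A_2\cdots A_s\mathbf 1\|$. Then
\[
|D_{s+1}-D_s|\le k(A_2)\cdots k(A_s)\,d_H(A_{s+1}\mathbf 1,\mathbf 1).
\]
Since $\E(D_1+\dots+D_s)=\E\log\|A_1\cdots A_s\mathbf 1\|$, we get $N\Lambda_m=\E D_1+\sum_{s\ge1}\E(D_{s+1}-D_s)$. For complex parameters near given real ones, the law of a block extends holomorphically to a complex measure $\nu$ of total mass one, and $\int k(A)\,d|\nu|$ stays below a constant less than $1$. So the series converges uniformly there.

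For $G_m$, exponentiate the weights and replace sums by maxima. The blocks do not expand $d_H$. If the leftmost position at the middle time of a block is heavy enough, all optimal $m$-paths use it, and the block collapses $d_H$ to zero. This event has positive probability. Taking $k(A)$ to be the indicator of its complement, we conclude as before.
\end{proof}

\section{Koornwinder moments and disjoint paths}\label{sec:koorn}

Let $Z_\ell$ be the generating function of staircase tableaux of size $\ell$ at $q=\gamma=\delta=0$, divided by $(\alpha\beta)^\ell$. Thus $Z_0=1$ and $Z_1=\alpha^{-1}+\beta^{-1}$. We need only two facts \cite{CW11,USW}: $Z_\ell$ is a polynomial in $\alpha^{-1},\beta^{-1}$, and for $\alpha,\beta>1/2$ it is the $\ell$th moment of the probability measure
\begin{equation}\label{eq:AW}
\varrho(x)\,dx\ \propto\ \frac{\sqrt{x(4-x)}\;dx}{(1-\alpha(1-\alpha)x)(1-\beta(1-\beta)x)},\qquad 0<x<4 .
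\end{equation}
This is the Askey--Wilson weight at $q=0$, in the variable $x=2+2\cos\theta$.

\begin{definition}[\cite{CW18}]
The \emph{Koornwinder moment} of $\kappa=(\kappa_1\ge\dots\ge\kappa_m\ge0)$ is
\[
K_\kappa=\frac{\det(Z_{\kappa_i+2m-i-j})_{i,j=1}^m}{\det(Z_{2m-i-j})_{i,j=1}^m}.
\]
\end{definition}

By Andr\'eief's identity, for $\alpha,\beta>1/2$ this is the mean of the Schur polynomial $s_\kappa(x_1,\dots,x_m)$ under the density proportional to $\prod_{i<j}(x_i-x_j)^2\prod_i\varrho(x_i)$.

Here is our first main result. It is proved in Section \ref{sec:formulas}.

\begin{theorem}\label{thm:tasep}
Let $\alpha,\beta>0$ and $1\le m\le (N+1)/2$, and put $h=N+1-2m$. Then
\[
G_m=\frac{K_{(h+1,h,\dots,h)}}{K_{(h,h,\dots,h)}},
\]
where both partitions have $m$ parts. At parameters where a determinant in a denominator vanishes, the right side is defined by continuity.
\end{theorem}

\begin{example}
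For $m=1$ we recover $G_1=Z_N/Z_{N-1}$. For $N=4$ and $m=2$, put $S=\alpha^{-1}+\beta^{-1}$ and $P=(\alpha\beta)^{-1}$. One finds $K_{(1,1)}=S+P$ and $K_{(2,1)}=S^2+3S+SP+2P$, so
\[
G_2=\frac1\alpha+\frac1\beta+3-\frac1{\alpha+\beta+1}.
\]
This case can be checked directly: two paths cover all vertices except one in the columns $0,2,4$ at each even time, and the best choice omits the lightest.
\end{example}

\begin{corollary}\label{cor:one}
If $\alpha=\beta=1$, then
\[
G_m=\frac{2m(2N+3-2m)}{N+2}.
\]
For any $\alpha,\beta>0$, if $N\to\infty$ and $m/N\to\rho\in[0,1/2]$, then $G_m/N\to4\rho(1-\rho)$.
\end{corollary}

So at $\alpha=\beta=1$ the increments $G_m-G_{m-1}$ form an arithmetic progression at every width. The second statement gives the ground state energy of nonintersecting lines in an exponential random medium at every density.

\section{Gustafson's integrals and a formula for the Lyapunov spectrum}\label{sec:lyap}

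For positive numbers $c_0,\dots,c_n$ with $n\ge2m$, define
\[
I_m(c_0,\dots,c_n)=\frac1{(4\pi)^m\,m!}\int_{\R^m}
\frac{\prod_{j=1}^m\prod_{i=0}^n|\Gamma(c_i+\ii y_j)|^2\ dy}
{\prod_j|\Gamma(2\ii y_j)|^2\ \prod_{i<j}|\Gamma(\ii y_i-\ii y_j)\Gamma(\ii y_i+\ii y_j)|^2}.
\]
By Stirling's formula the integrand decays exponentially. For $n=2m+1$ this is Gustafson's integral \cite{Gustafson}, equal to $\prod_{i<j}\Gamma(c_i+c_j)/\Gamma(\sum_i c_i)$. Its case $m=1$ is Wilson's integral, the $q\to1$ limit of the Askey--Wilson integral.

Our second main result determines all the exponents $\lambda_m=\Lambda_m-\Lambda_{m-1}$.

\begin{theorem}\label{thm:polymer}
Let $a,u,v>0$ and $1\le m\le (N+1)/2$. Then
\[
\lambda_1+\dots+\lambda_m=-\frac1N\,\frac{\partial}{\partial a}\log I_m(u,\underbrace{a,\dots,a}_{N},v).
\]
For all $u,v>-a$, the left side is the analytic continuation of the right side.
\end{theorem}

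\begin{example}
Let $N=2m$, and write $\psi=\Gamma'/\Gamma$. Gustafson's evaluation gives
\[
\Lambda_m=-(N-1)\psi(2a)-\psi(a+u)-\psi(a+v)+\psi(Na+u+v).
\]
This agrees with the determinant of the transfer matrix, which is $w_0\cdots w_N\sum_{i\text{ even}}w_i^{-1}$.
\end{example}

\begin{corollary}\label{cor:spacing}
Fix $a,u,v>0$ and $j\ge1$. As $N\to\infty$,
\[
\lambda_j=-2\psi(a)-\frac{|\psi''(a)|}{\psi'(a)}\cdot\frac{4j-1}{2N}+o(1/N).
\]
\end{corollary}

Thus the top exponents are asymptotically equally spaced, at distance of order $1/N$. Without disorder the spacing has order $1/N^2$.

\section{Patterns and local moves}\label{sec:patterns}

From now on $k=2m$ and $n=N+1$, so that $n\ge k$. We work in the wider strip with columns $0,\dots,n$, whose outer columns we call the \emph{walls}. A \emph{cut} is a sequence of vertices $p_i=(t_i,i)$, $0\le i\le n$, with $|t_i-t_{i-1}|=1$. It is \emph{rising} if $t_i$ increases and \emph{falling} if $t_i$ decreases. In this section $p_0=(0,0)$.

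For a vertex $p=(t,i)$ of a cut, let $y=(i+t)/2$ and $x=(i-t)/2$ be the numbers of rising and falling steps before it. An index $j\in\{1,\dots,k\}$ is \emph{free at $p$} if $j\le y$ or $j>k-x$. There are $\min(i,k)$ free indices.

\begin{definition}\label{def:pattern}
A \emph{pattern} on a cut assigns a positive number $z_j(p_i)$ to each vertex $p_i$ and each index $j$ free at $p_i$. In column $k-1$, the one remaining index receives the \emph{frozen} entry $1$. All other entries are \emph{absent}, and \emph{any term of a sum that involves an absent entry is omitted}.

Let $\pi(p)$ be the product of the entries at $p$. For an edge $e$ with earlier end $p$ and later end $p'$, put
\[
g(e)=\frac{\pi(p')}{\pi(p)},\qquad
E(e)=\sum_{j=1}^k\frac{z_j(p)}{z_j(p')}+\sum_{j=1}^{k-1}\frac{z_{j+1}(p')}{z_j(p)}.
\]
Let $\alt(z)=z_1z_3\cdots z_{k-1}/(z_2z_4\cdots z_k)$. Fix $u>0$, and give the edge $e_i=\{p_{i-1},p_i\}$ a \emph{label} $c_i>0$. The \emph{weight} of the pattern is
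\[
\wt(z)=\alt(z(p_n))^{-u}\prod_{i=1}^n g(e_i)^{-c_i}e^{-E(e_i)} .
\]
\end{definition}

All integrals over positive variables are taken against the logarithmic volume $\prod dz/z$. Let $\M(c)=\int\wt$ on the rising cut. This is finite by Proposition \ref{prop:mass}, whose proof uses nothing beyond Definition \ref{def:pattern}. The \emph{Gibbs law} on a labelled cut is the probability measure proportional to $\wt$.

Suppose that $b=(t,i)$, with $i\ge1$, is earlier than its neighbours in the cut. These are $l=(t+1,i-1)$ and, if $i<n$, $r=(t+1,i+1)$. A \emph{move} replaces $b$ by $p=(t+2,i)$. If $i<n$, the labels $c_i$ and $c_{i+1}$ change places, and we set $\theta=c_i+c_{i+1}$. If $i=n$, the label stays, and we set $\theta=c_n+u$. We call $\theta$ the \emph{shape} of $p$.

Let $S_j$ and $T_j$ be the sums of $z_j$ and of $1/z_j$ over the neighbours of $b$. Given a number $w>0$, define
\begin{equation}\label{eq:move}
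z_1(p)=wS_1,\qquad z_{j+1}(p)=\frac{S_{j+1}}{T_j\,z_j(b)}\quad(j<k\text{ free at }b),\qquad \tilde w=\frac1{T_k\,z_k(b)} .
\end{equation}
Note that $k$ is free at $b$, that $1$ is free at $p$, and that $j<k$ is free at $b$ exactly when $j+1$ is free at $p$. So \eqref{eq:move} defines a pattern $z'$ on the new cut.

\begin{lemma}\label{lem:move}
A move does not change $\int\wt$. If $z$ has the Gibbs law and $w$ is an independent inverse-gamma variable of shape $\theta$, then $z'$ has the Gibbs law on the new labelled cut.
\end{lemma}

\begin{proof}
The map $(z,w)\mapsto(z',\tilde w)$ is a bijection of positive orthants which preserves logarithmic volume. So it suffices to prove
\begin{equation}\label{eq:balance}
\wt(z)\,w^{-\theta}e^{-1/w}=\wt(z')\,\tilde w^{-\theta}e^{-1/\tilde w}.
\end{equation}
For $j<k$, the terms of $\sum E$ containing $z_j(b)$ are $z_j(b)T_j+S_{j+1}/z_j(b)$. After the move, those containing $z_{j+1}(p)$ are $z_{j+1}(p)T_j+S_{j+1}/z_{j+1}(p)$. These agree by \eqref{eq:move}, or trivially when both entries are frozen. The other terms that change are $z_k(b)T_k=1/\tilde w$ before and $S_1/z_1(p)=1/w$ after. So the exponentials in \eqref{eq:balance} match.

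If $j$ is free at both $b$ and $p$, then $S_j/T_j=z_j(l)z_j(r)$, where we read $r=l$ at the wall. If $i<k$, one further index is free only at $p$, and for it $S_j=z_j(r)$; one is free only at $b$, and for it $1/T_j=z_j(r)$. Multiplying the equations \eqref{eq:move} therefore gives
\[
\pi(p)\pi(b)=\pi(l)\pi(r)\,w/\tilde w .
\]
So on each edge that moves, the value of $g$ attached to the label is multiplied by $w/\tilde w$. At the wall $z_{j+1}(p)z_j(b)=z_{j+1}(l)z_j(l)$, and since $k$ is even this gives $\alt(z(p))=\alt(z(b))\,w/\tilde w$. Hence the powers in \eqref{eq:balance} match too.
\end{proof}

These moves lead from the falling cut to the rising cut, and reverse the order of the labels. At that point they stop, because there is no move in column $0$.

\section{The proof of the stationary distribution}\label{sec:stat}

In this section we interpret patterns as coordinates on a space in which the two walls play the same role. This allows the dynamics to continue, and relates it to $m$-paths.

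\subsection{The definition of our configurations}

Let $V=\R^k$. A (decorated) \emph{flag} is a sequence $\omega_j=f_1\wedge\dots\wedge f_j$, $0\le j\le k$, where $f_1,\dots,f_k$ is a basis of $V$. We write $\omega^*$ for a wedge product read backwards, so that $\omega_j^*=(-1)^{\binom j2}\omega_j$. For a flag placed at a vertex $p$ we put $X(p)=\omega_1(p)$.

\begin{definition}
A \emph{configuration} on a cut consists of a linear involution $\sigma$ of $V$ and a flag at each vertex, subject to the following conditions.
\begin{itemize}
\item If an edge has earlier end $p$ and later end $p'$, then for $j<k$
\[
\omega_{j+1}(p')=\begin{cases}X(p')\wedge\omega_j(p)&\text{if $p'$ is to the right of $p$},\\
\omega_j(p)\wedge X(p')&\text{if $p'$ is to the left of $p$}.\end{cases}
\]
\item We have $\sigma\omega_j=\omega_j^*$ on the left wall, and $(-\sigma)\omega_j=\omega_j^*$ on the right wall. Here a linear map acts on every factor of a wedge product.
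\end{itemize}
Configurations are taken modulo $GL(V)$. The \emph{mirror image} of a configuration is obtained by $i\mapsto n-i$, $\omega\mapsto\omega^*$, $\sigma\mapsto-\sigma$, and is again a configuration.
\end{definition}

The condition on the left wall says that $\sigma f_j\equiv(-1)^{j-1}f_j$ modulo $f_1,\dots,f_{j-1}$. So the eigenspaces $V^\pm$ of $\sigma$ have dimension $m$. We write $X=X^++X^-$ accordingly.

Now consider a move $b\to p$ with weight $w$. Away from the walls, put $X(p)=w(X(l)+X(r))$ and, for $j\ge1$,
\begin{equation}\label{eq:flagmove}
\omega_{j+1}(p)=w\,X(r)\wedge\omega_{j-1}(b)\wedge X(l).
\end{equation}
This equals both $X(p)\wedge\omega_j(l)$ and $\omega_j(r)\wedge X(p)$, so the edge conditions hold. On the right wall, supply the missing neighbour by $\omega_j(r)=((-\sigma)\omega_j(l))^*$, which satisfies the edge condition with $b$, and use the same rule with $w/2$ in place of $w$. Then $X(p)=wX^-(l)$, and the wall condition at $p$ follows from the symmetry of \eqref{eq:flagmove}. The move on the left wall is the mirror image of this one. We will see that $\omega_k(p)\ne0$ in all the cases that we use.

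By construction, \emph{$X^+$ solves \eqref{eq:rec} on the columns $0,\dots,N$}, and $X^-$ solves the same recursion on the columns $1,\dots,n$.

\subsection{The interpretation of patterns in terms of flags}

Let $o=(0,0)$ be the left end of the cut. For a vertex $p$, with $x$ and $y$ as in Section \ref{sec:patterns}, put
\[
\tau_j(p)=\frac{\omega_j(p)\wedge\omega_{k-j}(o)}{\omega_k(o)},\qquad 0\le j\le k .
\]
Suppose that the cut is rising or falling, or that the configuration was obtained by moves from one on the falling cut. Then
\begin{equation}\label{eq:zeros}
\tau_j(p)=0\ \text{ for } y<j<k-x,\qquad\text{and}\qquad \tau_y(p)=\tau_{k-x}(p)\ \text{ if } x+y\le k .
\end{equation}
Indeed, follow the edges from $b_0=(-x,x)$ to $p$ and to $o$. For $y\le j\le k-x$ they show that the numerator of $\tau_j(p)$ is $U\wedge\omega_{j-y}(b_0)\wedge\omega_{k-x-j}(b_0)\wedge U'$, with $U$ and $U'$ independent of $j$.

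We call the configuration \emph{positive} if $\tau_j(p)>0$ whenever $j\le y$ or $j\ge k-x$. Its \emph{pattern} is then $z_j(p)=\tau_j(p)/\tau_{j-1}(p)$. By \eqref{eq:zeros}, the absent entries are exactly those involving a vanishing $\tau$, the frozen entry is $1$, and $\pi(p)=\tau_k(p)$.

\begin{lemma}\label{lem:bijection}
Every pattern on the rising cut comes from a unique positive configuration.
\end{lemma}

\begin{proof}
Normalize $\omega_j(o)=\mathbf e_{k-j+1}\wedge\dots\wedge\mathbf e_k$, so that $\tau_j(p)$ is the coefficient of $\mathbf e_1\wedge\dots\wedge\mathbf e_j$ in $\omega_j(p)$. The flags are determined by the vectors $X_i=X(p_i)$, $i\ge1$. In a positive configuration the leading principal minors of $(X_1,\dots,X_k)$ are nonzero, so the remaining lower unitriangular freedom makes this matrix upper triangular. For $j\le\min(i,k)$, the number $\tau_j(p_i)$ involves only the first $j$ coordinates of $X_i$, and is affine in the $j$th with slope $\pm\tau_{j-1}(p_{i-1})\neq0$. We can therefore solve for the coordinates one at a time, uniquely.

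All $\tau_j(p_n)$ are nonzero, so the two wall flags are transverse. Choose a basis adapted to the left flag whose reverse is adapted to the right flag. Any admissible $\sigma$ preserves both flags, and so acts on this basis with signs $+,-,+,\dots$. As $k$ is even, this involution satisfies both wall conditions.
\end{proof}

\begin{lemma}\label{lem:match}
A move in a column $i\ge1$ preserves positivity, and acts on patterns by \eqref{eq:move}.
\end{lemma}

\begin{proof}
Away from the wall, we claim that
\begin{equation}\label{eq:tau}
\tau_j(p)\,\tau_{j-1}(b)=w\bigl(\tau_j(l)\tau_{j-1}(r)+\tau_j(r)\tau_{j-1}(l)\bigr).
\end{equation}
For $j=1$ this is the definition of $X(p)$. For $j\ge2$, write $\omega_{j-1}(b)=\omega_{j-2}(b)\wedge f$ and $\omega_{k-j+1}(o)=f'\wedge\omega_{k-j}(o)$. Put $L=X(l)$, $R=(-1)^jX(r)$, and $[A,B]=\omega_{j-2}(b)\wedge A\wedge B\wedge\omega_{k-j}(o)/\omega_k(o)$. Then \eqref{eq:tau} is the Pl\"ucker relation
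\[
[R,L][f,f']=[f,L][R,f']+[R,f][L,f'].
\]
On the right wall, the supplied neighbour has $\tau_j(r)=\tau_j(l)$. To see this, use the wall condition at $o$ and $\det(-\sigma)=(-1)^m$: the sign relating the two has exponent $\binom j2+\binom{k-j+1}2+m$, which is even. So there \eqref{eq:tau} becomes $\tau_j(p)\tau_{j-1}(b)=w\,\tau_j(l)\tau_{j-1}(l)$.

Let $x,y$ refer to $p$. If $1\le j\le y$ or $j\ge k-x$, then $\tau_{j-1}(b)>0$, and at least one term on the right of \eqref{eq:tau} is positive. So positivity is preserved. If $j<k$ is free at $b$, then $\tau_j(l)\tau_j(r)>0$, and the relations for $j+1$ and $j$ read
\[
\tau_{j+1}(p)\tau_j(b)=w\,\tau_j(l)\tau_j(r)S_{j+1},\qquad
\tau_j(p)\tau_{j-1}(b)=w\,\tau_j(l)\tau_j(r)T_j .
\]
Their quotient is the middle equation of \eqref{eq:move}, and the case $j=1$ of \eqref{eq:tau} is the first.
\end{proof}

\subsection{Changing walls}

Let $\G_c$ be the law of the positive rising configuration whose pattern has the Gibbs law with labels $c=(c_1,\dots,c_n)$.

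\begin{proposition}\label{prop:mirror}
The mirror image of a positive rising configuration is a positive falling configuration. Under $\G_c$ its pattern has the Gibbs law with labels $(c_n,\dots,c_1)$, and $\int\wt=\M(c)$ on this labelled falling cut.
\end{proposition}

\begin{proof}
Choose $X_0,X_{-1},\dots,X_{1-k}$ so that $\omega_j(p_i)=X_i\wedge X_{i-1}\wedge\dots\wedge X_{i-j+1}$ for all $i\ge0$. For an interval $A=[i,i']$ of length $|A|=i'-i$, put
\[
\tau_j(A)=\omega_j(p_{i'})\wedge\omega_{k-j}(p_i)/\omega_k(p_i).
\]
These numbers satisfy \eqref{eq:zeros} with $y=|A|$ and $x=0$. Call $A$ positive if $\tau_j(A)>0$ for $j\le\min(|A|,k)$, and define $z_j(A)$ as before. Any maximal chain $A_0\subset\dots\subset A_n=[0,n]$ of positive intervals gives a pattern on the rising cut. The step of the chain that adds $[i-1,i]$ has $g=\omega_k(p_i)/\omega_k(p_{i-1})$, and we give it the label $c_i$.

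Suppose that two chains differ in one interval, say $D\subset B\subset A$ and $D\subset C\subset A$. The three-term Pl\"ucker relation for the vectors $X_i$ gives
\[
\tau_j(B)\tau_j(C)=\tau_j(A)\tau_j(D)+\tau_{j+1}(A)\tau_{j-1}(D),
\]
where $\tau_{-1}=\tau_{k+1}=0$. So $C$ is positive if $A,B,D$ are. Dividing the relations for $j$ and $j-1$, we find for each free $j$ that
\begin{equation}\label{eq:toggle}
z_j(B)\,z_j(C)=\frac{z_j(D)+z_{j+1}(A)}{z_j(A)^{-1}+z_{j-1}(D)^{-1}} .
\end{equation}
Write the right side as $S/T$. The terms of $\sum E$ containing $z_j(B)$ are $S/z_j(B)+Tz_j(B)$, and these do not change when $B$ is replaced by $C$. So the change of chain is a bijection of patterns which preserves weight and logarithmic volume.

Such changes lead from the chain $([0,i])_i$ to the chain $A_i=[n-i,n]$. In the mirror image, column $i$ has $\tau_j=\tau_{k-j}(A_i)/\tau_k(A_i)$. It is therefore positive, with $z_j=1/z_{k+1-j}(A_i)$. This substitution turns rising patterns into falling ones. It preserves volume and each $g(e)$ and $E(e)$, and it preserves $\alt$ because $k$ is even.
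\end{proof}

\begin{lemma}\label{lem:swap}
There is a map on positive rising configurations which changes only the flag at $p_{n-1}$, fixes all the vectors $X^+(p_i)$, and sends $\G_c$ to $\G_{(c_1,\dots,c_{n-2},c_n,c_{n-1})}$.
\end{lemma}

\begin{proof}
Use the chain $A_i=[n-i,n]$. Apply \eqref{eq:toggle} to the one free entry $z_1(A_1)=\omega_k(p_n)/\omega_k(p_{n-1})$, and regard the result as a new pattern on the same chain. This preserves $\sum E$ and volume, and exchanges the first two values of $g$. So it has the stated effect on $\G_c$.

The same change is produced by $X_{n-1}\mapsto X_{n-1}+sX_n$ for a suitable $s\in\R$. Indeed, this substitution affects only the flag at $p_{n-1}$, and it changes $\omega_k(p_{n-1})$ by $s\,\tau_1(A_2)\,\omega_k(p_{n-2})$, where $\tau_1(A_2)\neq0$. The wall flags, and hence $\sigma$, are unchanged, and $X_n\in V^-$.
\end{proof}

Let $R_s$ be the rising cut $\{(2s+i,i)\}$. The vertices later than $R_0$ are divided into triangles, based alternately on the left wall and on the right wall. To fill one triangle, we take the mirror image and then move from the falling cut to the rising cut. Each of these two operations reverses the labels. Lemmas \ref{lem:move} and \ref{lem:match} and Proposition \ref{prop:mirror} thus give the following.

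\begin{proposition}\label{prop:period}
A positive configuration on $R_0$, together with arbitrary positive weights, determines flags at all later vertices. If it has law $\G_c$, and the weights are independent inverse-gamma variables with the shapes prescribed by the labels, then the configuration on $R_n$ has law $\G_c$.
\end{proposition}

\subsection{From flags to disjoint paths}

Let $\xi^\pm(t)$ be the vector of $m\times m$ minors of the vectors $X^\pm(t,i)$, indexed by the positions at time $t$ in the corresponding strip of width $N$. For a flag at $(t,0)$ with basis $f_1,\dots,f_k$, put
\[
\Delta(t)=f_1^+\wedge f_3^+\wedge\dots\wedge f_{k-1}^+\ \in\textstyle\bigwedge^mV^+\cong\R .
\]
By the wall condition, $\Delta(t)$ is nonzero and does not depend on the choice of basis.

\begin{lemma}\label{lem:sign}
Start from a positive configuration on $R_0$, with any positive weights.
\begin{enumerate}
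\item For large even $t$, $\pm\Delta(t)$ is the leftmost coordinate of $\xi^+(t-2m+2)$ times a product of $m(m-1)$ weights.
\item For $t_0>n$, the vector $\xi^+(t_0)$ is nonzero, and its nonzero coordinates have the same sign. The same holds for $\xi^-(t_0)$.
\item $|\Delta(2)/\Delta(0)|$ equals $g(e)$, where $e$ is the edge created by the first move, computed in the mirror image.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By the edge conditions we may take $f_{j+1}=\pm X(t-j,j)$. So $\pm\Delta(t)$ is the determinant of the vectors $X^+(t-2i,2i)$, $0\le i<m$. Disjoint paths ending at these vertices occupy the leftmost position at time $t-2m+2$, and their later steps are forced. Now apply the Lindstr\"om--Gessel--Viennot lemma.

(2) Let $J$ be the leftmost position at a large even time $t$. By (1), the sum $\sum_I\xi^+_I(t_0)A_{t_0,t}(I,J)$ is nonzero for \emph{all} positive weights, so its sign does not depend on the weights. All $A_{t_0,t}(I,J)$ are positive. The coordinate $\xi_I^+(t_0)$ depends on the weights at time $t_0$ only through the factor $\prod_{p\in I}w_p$. Letting these $m$ weights tend to infinity shows that $\xi_I^+(t_0)$ is zero or has the sign of the sum. For $\xi^-$, use the right wall.

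(3) Pass to the mirror image, where the move $b\to p$ is on the right wall. Choose the basis $\mathbf e_j$ from the proof of Lemma \ref{lem:bijection} to consist of eigenvectors of the involution. A flag on the right wall has a unique basis with $f_j\in z_j\mathbf e_j+\langle\mathbf e_{j+1},\dots,\mathbf e_k\rangle$. Both flags are stable under the involution, so $f_j$ lies in the same eigenspace as $\mathbf e_j$. Hence $\Delta=\pm z_1z_3\cdots z_{k-1}\,\mathbf e_1\wedge\mathbf e_3\wedge\dots\wedge\mathbf e_{k-1}$. Using $z_j(b)=z_j(l)z_{j+1}(l)/z_{j+1}(p)$ for odd $j$, the required ratio is $\pi(p)/\pi(l)$.
\end{proof}

From $R_0$ to $R_1$, the shapes in columns $0,\dots,n$ are
\begin{equation}\label{eq:row}
c_1+u,\quad c_1+c_2,\quad\dots,\quad c_1+c_n,\quad c_1+u,
\end{equation}
and the labels on $R_1$ are $c'=(c_2,\dots,c_n,c_1)$.

\begin{proposition}\label{prop:row}
If the configuration on $R_0$ has law $\G_c$, then the one on $R_1$ has law $\G_{c'}$.
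\end{proposition}

\begin{proof}
Start a second process from $\G_{c'}$ on $R_1$, and give both processes the same weights after $R_1$. By Proposition \ref{prop:period}, the law of each is periodic in time with period $2n$. Fix $t_0>n+2$, and let $\xi(t)$ be the pair $(\xi^+(t),\xi^-(t))$, each taken up to a scalar. For each process, the law of $\xi(t_0+2n\ell)$ does not depend on $\ell\ge0$. By Lemma \ref{lem:sign}(2) and Birkhoff's theorem, the distance between the two values of $\xi(t_0+2n\ell)$ tends to zero almost surely. So $\xi(t_0)$ has the same law in both processes.

Now $\xi(t_0)$ determines the vectors $X(t_0,i)$ up to $GL(V^+)\times GL(V^-)$. With the later weights, which are independent of it, it determines all later vectors. By the edge conditions it then determines the configuration on $R_{1+n\ell}$ for large $\ell$. So the two processes have the same law on that cut, and by periodicity on $R_1$.
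\end{proof}

\begin{theorem}\label{thm:stat}
Let $a,u,v>0$ and $c=(a,\dots,a,v)$. Take a configuration with law $\G_c$ on $R_0$, and evolve the vectors $X^+(p_0),\dots,X^+(p_N)$ by the log-gamma recursion \eqref{eq:rec}. Then, modulo $GL(V^+)$, they have the same law on every cut $R_s$. Moreover,
\[
\Lambda_m=-\frac{\partial\log\M}{\partial c_1}(a,\dots,a,v).
\]
\end{theorem}

\begin{proof}
Move from $R_0$ to $R_1$, and then apply Lemma \ref{lem:swap}. By Proposition \ref{prop:row} the law is again $\G_c$, so we may repeat. The shapes \eqref{eq:row} in columns $0,\dots,N$ are $a+u,2a,\dots,2a,a+v$, and the swaps do not affect $X^+$. This proves the first statement.

Lemma \ref{lem:sign}(1) and (2) remain true for $X^+$ in the presence of swaps, since these do not affect the flags in columns $0,\dots,n-2$. They show that $s^{-1}\log|\Delta(2s)|\to\Lambda_m$ in probability. By Lemma \ref{lem:sign}(3), each ratio $|\Delta(2s+2)/\Delta(2s)|$ is distributed as $g(e)$ for an edge with label $c_1$, under a Gibbs law whose normalizing constant is $\M(c)$ for all $c$. Hence
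\[
\E\,g(e)^{-\eta}=\M(c_1+\eta,c_2,\dots,c_n)/\M(c)
\]
for $\eta$ near $0$. The logarithms of the ratios are thus identically distributed and integrable, so their averages are uniformly integrable. It follows that $\Lambda_m=\E\log g(e)=-\partial_{c_1}\log\M$.
\end{proof}

\section{The proof of our formulas}\label{sec:formulas}

\subsection{The partition function of the patterns}

For $z\in\R_{>0}^k$, let $\Phi_c(z)$ be the integral of $\prod_i g(e_i)^{-c_i}e^{-E(e_i)}$ over the rising patterns with last column $z$. Thus $\M(c)=\int\Phi_c\alt^{-u}$. When there are exactly $k$ labels $\mu_1,\dots,\mu_k$, we have $\Phi_\mu(z)=e^{-1/z_k}\Psi_\mu(z)$, where $\Psi_\mu$ is the $GL_k$ Whittaker function. The definition gives $|\Psi_\mu|\le\Psi_{\re\mu}$ and $\Psi_\mu(\epsilon z)=\epsilon^{-\sum\mu_j}\Psi_\mu(z)$.

We use three known facts; see \cite[Sections 2, 3 and 5]{OSZ}. The first two are
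\begin{align}
\int\Phi_c\Psi_\mu&=\prod_{i=1}^n\prod_{j=1}^k\Gamma(c_i+\mu_j),\label{eq:cauchy}\\
\int e^{-1/z_k}\alt(z)^{-u}\,\Psi_\mu(z)&=\prod_j\Gamma(u+\mu_j)\prod_{i<j}\Gamma(\mu_i+\mu_j),\label{eq:littlewood}
\end{align}
valid when all arguments of $\Gamma$ have positive real part. The third is the Plancherel theorem: $f\mapsto\int f\Psi_{-\ii y}$ is an isometry from $L^2(\R^k_{>0})$ onto the symmetric functions in $L^2(\R^k,\mathsf s(y)dy)$, where
\[
\mathsf s(y)^{-1}=(2\pi)^kk!\prod_{i\ne j}\Gamma(\ii y_i-\ii y_j).
\]

\begin{proposition}\label{prop:mass}
For $n\ge2m$ and positive $u,c_1,\dots,c_n$, we have $\M(c)=I_m(u,c_1,\dots,c_n)$.
\end{proposition}

\begin{proof}
First note that $\Phi_c\in L^2$. For $n=k$ this follows from $\Phi_c\le\Psi_c$ and \eqref{eq:cauchy}. Each further column acts by a kernel that is bounded by convolution with an integrable function.

Suppose that $n>2k$. Fix a small $\eta>0$ and put $\mu_j=\eta+\ii y_j$. Plancherel inversion for $\Phi_{c-\eta}$, together with \eqref{eq:cauchy}, gives
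\[
\Phi_c(z)=\int\Psi_\mu(z)\prod_{i,j}\Gamma(c_i-\mu_j)\,\mathsf s(y)\,dy .
\]
Here $\prod|\Gamma(c_i-\mu_j)|\,\mathsf s(y)$ decays exponentially because $n>2k$. So Fubini's theorem and \eqref{eq:littlewood} show that $\M_\epsilon:=\int e^{-\epsilon/z_k}\Phi_c\alt^{-u}$ equals
\[
\int\epsilon^{-\sum\mu_j}\prod_{i<j}\Gamma(\mu_i+\mu_j)\prod_j\Gamma(u+\mu_j)\prod_{i,j}\Gamma(c_i-\mu_j)\,\mathsf s(y)\,dy .
\]
By monotone convergence, $\M_\epsilon\to\M(c)$ as $\epsilon\to0$. Now write
\[
\frac{\Gamma(\mu_i+\mu_j)}{\Gamma(\mu_i-\mu_j)\Gamma(\mu_j-\mu_i)}
=\frac{\mu_i-\mu_j}{\mu_i+\mu_j}\cdot H_{ij},\qquad
H_{ij}=\Gamma(1+\mu_i+\mu_j)\,\frac{\sin\pi(\mu_j-\mu_i)}{\pi}.
\]
By Schur's identity, the product of the fractions $(\mu_i-\mu_j)/(\mu_i+\mu_j)$ over $i<j$ is their Pfaffian. The rest of the integrand is antisymmetric, so we may replace the Pfaffian by
\[
(2m-1)!!\,\prod_{i=1}^m\frac{\mu_{2i-1}-\mu_{2i}}{\mu_{2i-1}+\mu_{2i}} .
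\]
Move each $\mu_{2i}$ to the line $\re\mu_{2i}=-2\eta$. The only pole crossed is $\mu_{2i}=-\mu_{2i-1}$, and each term in which some residue is not taken is $O(\epsilon^\eta)$. In the remaining term $\mu=(\nu_1,-\nu_1,\dots,\nu_m,-\nu_m)$. The $i$th pair contributes
\[
2\pi\cdot2\nu_iH_{2i-1,2i}=\frac{2\pi}{\Gamma(2\nu_i)\Gamma(-2\nu_i)} .
\]
By the reflection formula, the four factors $H$ between the $i$th and $j$th pairs multiply to $1/\prod_{\pm,\pm}\Gamma(\pm\nu_i\pm\nu_j)$. The overall constant is $(2m-1)!!\,(2\pi)^m/((2\pi)^{2m}(2m)!)=1/((4\pi)^mm!)$. Moving the $\nu_i$ to the imaginary axis gives $I_m(u,c)$.

For $k\le n\le2k$ we use descending induction on $n$. Add a column with label $C$, and write its entries as $z_j/\gamma_j$. Then
\[
\frac{\M(c,C)}{\Gamma(C)^k}=\int\Phi_c(z)\alt(z)^{-u}\;\E\Bigl[\alt(\gamma)^u\exp\Bigl(-\sum_{j<k}\frac{z_{j+1}}{z_j\gamma_{j+1}}\Bigr)\Bigr],
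\]
where the $\gamma_j$ are independent gamma variables of shape $C$. As $C\to\infty$, the expectation tends to $1$ for each $z$, and it is at most $\E\alt(\gamma)^u$, which also tends to $1$. By Fatou's lemma and this bound, the left side tends to $\M(c)$. On the other hand $|\Gamma(C+\ii y)|/\Gamma(C)$ is at most $1$ and tends to $1$, so $I_m(u,c,C)/\Gamma(C)^k\to I_m(u,c)$.
\end{proof}

\subsection{The main theorems}

\begin{proof}[Proof of Theorem \ref{thm:polymer}]
Combine Theorem \ref{thm:stat} and Proposition \ref{prop:mass}, and use the symmetry of $I_m$ in its parameters. The last statement follows from Lemma \ref{lem:analytic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tasep}]
By Lemma \ref{lem:analytic} it suffices to treat $\alpha=\frac12+u$ and $\beta=\frac12+v$ with $u,v>0$. Consider the polymer with parameters $(\epsilon a,\epsilon u,\epsilon v)$. If $w$ is inverse-gamma of shape $\epsilon\theta$, then $\epsilon\log w$ is distributed as an exponential variable of rate $\theta$ minus $\epsilon\log\gamma$, where $\gamma$ is an independent gamma variable of shape $1+\epsilon\theta$. There are $O(4^{mT})$ different $m$-paths of duration $2T$. Hence at $a=\frac12$ we have $\epsilon\Lambda_m=G_m+O(\epsilon)$.

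In $I_m(\epsilon u,\epsilon a,\dots,\epsilon a,\epsilon v)$, substitute $\epsilon y$ for $y$ and write each $\Gamma(s)$ as $\Gamma(1+s)/s$. The resulting quotient of gamma functions tends to $1$, and by Stirling's formula it is bounded uniformly in $y$ and in $\epsilon\le1$. So, after division by a factor independent of $a$, the integral converges to
\[
J(a)=\int_{\R^m}\prod_{i<j}(y_i^2-y_j^2)^2\prod_j\frac{y_j^2\,dy_j}{(y_j^2+u^2)(y_j^2+v^2)(y_j^2+a^2)^N},
\]
which is finite because $N+1\ge2m$. By Proposition \ref{prop:mass} and H\"older's inequality, $\log I_m$ is convex in $a$, so the derivatives converge as well. Therefore $G_m=-\frac1N(\log J)'(\frac12)$. This is the mean of $\sum_jx_j$, where $x_j=1/(y_j^2+\frac14)$, under the normalized integrand of $J(\frac12)$.

Finally we change variables. We have $y^2=(4-x)/(4x)$ and $y^2+u^2=x^{-1}-\alpha(1-\alpha)$, so by \eqref{eq:AW}
\[
\frac{y^2\,dy}{(y^2+u^2)(y^2+v^2)}\ \propto\ \frac{\varrho(x)\,dx}{x}.
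\]
Also $y_i^2-y_j^2=(x_j-x_i)/(x_ix_j)$. The density of the $x_j$ is thus proportional to
\begin{equation}\label{eq:ensemble}
\prod_{i<j}(x_i-x_j)^2\prod_jx_j^{N+1-2m}\varrho(x_j).
\end{equation}
Since $s_{(h,\dots,h)}=\prod_jx_j^h$ and $s_{(h+1,h,\dots,h)}=\prod_jx_j^h\cdot\sum_jx_j$, the theorem follows.
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Corollary \ref{cor:one}]
For $\alpha=\beta=1$, \eqref{eq:ensemble} is the Jacobi ensemble with weight $x^{A-1}(4-x)^{B-1}$, where $A=h+\frac32$ and $B=\frac32$. By Aomoto's formula \cite{Aomoto}, the mean of $\sum x_j$ is $4m(A+m-1)/(A+B+2m-2)$, which is the stated value. Rescaling the weights in the two outer columns changes $G_m$ by at most $|\alpha^{-1}-1|+|\beta^{-1}-1|$, and this gives the limit for general rates.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:spacing}]
By Theorem \ref{thm:polymer}, $\Lambda_m$ is the mean of $-2\sum_j\re\psi(a+\ii y_j)$ under the normalized integrand of $I_m$. The function $|\Gamma(a+\ii y)|^2$ decreases strictly in $|y|$, and near $0$ it equals $\Gamma(a)^2e^{-\psi'(a)y^2+O(y^4)}$. Near the origin, the factors not involving $a$ are asymptotic to a multiple of $\prod y_j^2\prod_{i<j}(y_i^2-y_j^2)^2$, which has degree $2m^2$. Laplace's method therefore gives
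\[
\Lambda_m=-2m\psi(a)+\psi''(a)\,\frac{2m^2+m}{2N\psi'(a)}+o(1/N).
\]
Now take differences in $m$, and recall that $\psi''(a)<0$.
\end{proof}

\section{Open problems}\label{sec:open}

\subsection{Partial asymmetry}
Koornwinder moments are defined for all five parameters of the ASEP, whereas last passage percolation needs $q=\gamma=\delta=0$.

\begin{problem}
Define higher currents $1/G_m$ for the general ASEP, and express them through multivariate Askey--Wilson integrals.
\end{problem}

\subsection{A combinatorial proof}
The number $m(2N+3-2m)$ in Corollary \ref{cor:one} is the number of edges of an $m$-triangulation of an $(N+2)$-gon.

\begin{problem}
Explain this, and prove Theorem \ref{thm:tasep} directly in terms of tableaux. Find a similar meaning for $K_\kappa$ when $\kappa$ is far from rectangular.
\end{problem}

\subsection{The continuum limit}
At high temperature the log-gamma polymer on a wide strip approximates the stochastic heat equation on an interval.

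\begin{problem}
Justify this limit in Theorem \ref{thm:polymer}, and so obtain the Lyapunov spectrum of the stochastic heat equation with Robin boundary conditions.
\end{problem}

\end{document}
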